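\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbf{1}[#1]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Exact Threshold for Certifying Cuts in Random Regular Graphs}
\author{Claude}
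\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the best upper bound on the maximum $k$-cut of a random $d$-regular graph that low-degree polynomials can certify, for every $d\ge3$ and $k\ge2$. It is the supremum $\gamma_{d,k}$ of the maximum $k$-cut over $d$-regular Ramanujan graphs. Any larger bound is certified in polynomial time, and by polynomials of degree $O(\sqrt n\log^2n)$. Any smaller bound requires degree $\Omega(n)$. These statements need no conjecture and no divisibility condition. Under the Kunisky--Yu conjecture on random lifts, $\gamma_{d,k}$ is also the exact threshold for polynomial time. For Max-Cut we locate the threshold within $0.001$ for $d=3,4$, exactly when $d-1$ is a square, and up to $O(d^{-2})$ in general.

The main tool is a bound on the low-degree likelihood ratio, up to linear degree, for a general family of planted regular graphs below the Kesten--Stigum threshold. The family includes noisy random lifts, for which earlier lower bounds reached logarithmic degree. We use this bound to prove that these planted graphs are exactly Ramanujan with probability bounded away from zero.
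\end{abstract}

\section{Introduction}

Knowing the typical optimum of a random combinatorial problem is different from being able to prove, for a given instance, that its optimum is no larger. The second task is called \emph{certification}, and it often appears to be much harder. We study it for the uniform distribution $\sG_{n,d}$ on simple $d$-regular graphs with $n$ vertices, and for the maximum $k$-cut
\[
\MC_k(G)=\max_{\sigma:V\to[k]}\frac{|\{uv\in E:\sigma(u)\ne\sigma(v)\}|}{|E|}.
\]
Throughout, $d\ge3$ is fixed and $q=\sqrt{d-1}$. If $d=\lambda_1\ge\dots\ge\lambda_n$ are the adjacency eigenvalues of $G$, we put $\lambda(G)=\max_{i\ge2}|\lambda_i|$. We call $G$ \emph{Ramanujan} if $\lambda(G)\le2q$, so bipartite graphs are excluded.

\paragraph{The spectral certificate and the equitable planting.}
Hoffman's inequality \cite{Hof70} states that $\MC_k(G)\le\frac{k-1}{k}(1+|\lambda_n|/d)$. Friedman \cite{Fri08} proved that $\lambda(G)\le2q+o(1)$ with high probability under $\sG_{n,d}$. Together they certify
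\begin{equation}\label{eq:hoffman}
\MC_k(G)\le\frac{k-1}{k}\Big(1+\frac{2q}{d}\Big)+o(1).
\end{equation}
Bandeira, Banks, Kunisky, Moore and Wein \cite{BBKMW} gave evidence that this is optimal for large $d$. They conjectured that a noisy \emph{equitable stochastic block model} cannot be efficiently distinguished from $\sG_{n,d}$ when its planted eigenvalue lies in $(-2q,2q)$. Their main theorem deduces that it is hard to certify any bound below $\frac{k-1}{k}(1+\lambda/d)$, whenever $0\le\lambda<2q$, $\lambda\le d/(k-1)$ and $k$ divides $d+\lambda$. The divisibility condition can cost up to $k$ in $\lambda$, and it makes the result vacuous for Max-Cut in cubic graphs.

\paragraph{Planting Ramanujan graphs.}
Kunisky and Yu \cite{KY24} extended the conjecture to noisy random lifts of any Ramanujan graph. A lift inherits the cuts of its base, so their conjecture makes it hard to certify any bound below
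\[
\gamma_{d,k}=\sup\{\MC_k(H):H\text{ is a simple $d$-regular Ramanujan graph}\}.
\]
They found base graphs with large cuts for $d=3,4$. Nagda, Raghavan and Thakurta \cite{NRT25} singled out the quantity $\gamma_{d,2}$, found a better base graph for $d=4$ by computer search, and gave certificates that beat \eqref{eq:hoffman} for $d=3,4$. Their upper and lower bounds do not meet, and they raised the possibility of a complete characterization. (Both papers allow multigraphs. We will see that this does not change the supremum.)

\paragraph{The exact threshold.}
We show that $\gamma_{d,k}$ is the threshold for every $d$ and $k$. The certificate comes from an inequality valid for all $d$-regular graphs:
\begin{equation}\label{eq:main}
\MC_k(G)\le\gamma_{d,k}+\theta(G),\qquad \theta(G)=\operatorname{arccosh}\max\Big\{1,\frac{\lambda(G)}{2q}\Big\}.
\end{equation}
In the other direction, we prove unconditionally that polynomials need degree $\Omega(n)$ to certify a bound below $\gamma_{d,k}$. Every function of a $d$-regular graph has degree at most $dn/2$, so this order is optimal.

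\paragraph{Why does a lower bound produce a certificate?}
Checking that $G$ is Ramanujan proves $\MC_k(G)\le\gamma_{d,k}$. By the work of Huang, McKenzie and Yau \cite{HMY24}, however, the check succeeds with probability only about $0.69$. To succeed with high probability we relax it, and must then exclude graphs that are nearly Ramanujan but have much larger cuts.

Given such a graph, take a large random lift and rewire a small fraction of its edges. Our lower bound says that polynomials of degree $o(n)$ cannot separate the result from a random regular graph. We also construct a polynomial of degree $n^{0.91+o(1)}$ that is tiny on every non-Ramanujan graph and close to $1$ on a constant fraction of all regular graphs. It follows that the rewired lift is sometimes exactly Ramanujan, and it still has almost the same cut. This gives \eqref{eq:main}.

\paragraph{The case $k=2$.}
The characterization reduces the computational question to an extremal one, which can be attacked directly. For Max-Cut we obtain the following bounds on the threshold.
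\begin{center}
\begin{tabular}{c|c|c}
$d$ & previously \cite{KY24,NRT25} & here\\ \hline
$3$ & $[0.9444,\,0.953]$ & $[0.9449,\,0.9454]$\\
$4$ & $[0.9112,\,0.916]$ & $[0.9112,\,0.9119]$\\
$5$ & at most $0.9$, by \eqref{eq:hoffman} & exactly $8/9$
\end{tabular}
\end{center}
For large $d$ we find the first correction to \eqref{eq:hoffman}. It has order $d^{-3/2}$ and oscillates with the fractional part of $2\sqrt{d-1}$.

\subsection{Low-Degree Polynomials as Evidence of Hardness}

For a planted distribution $\PP$ and a null distribution $\QQ$, the norm of the \emph{low-degree likelihood ratio} is
\[
\|L^{\le D}\|=\sup\{\E_\PP f:\ \deg f\le D,\ \E_\QQ f^2\le1\}.
\]
Boundedness of this norm is a standard form of evidence that testing is hard; see \cite{KWB19}. Kothari, Vempala, Wein and Xu \cite{KVWX23} adapted the framework to certification. Low-degree bounds do not imply polynomial-time hardness in general \cite{Mao26}, so we keep the two kinds of statement separate.

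For regular graphs the difficulty is that the edges are dependent. The low-degree results of \cite{BBKMW} concern Gaussian models and block models with independent edges. Their evidence for regular graphs comes from belief propagation and the local statistics hierarchy, and \cite{KY24} uses the latter as well. Recently Yu \cite{Yu26} ruled out symmetric polynomial threshold functions of degree $c\log n$ for detecting noisy lifts, and asked whether degree $\omega(\log n)$ or $n^{\Omega(1)}$ can be reached. We reach degree $cn$ for $\|L^{\le D}\|$. We do not treat threshold functions.

\subsection{Notation}

Limits are taken as $n\to\infty$ unless stated otherwise. Positive constants $c,C$ may change from line to line and may depend on all fixed parameters, but not on $n$ or on the degree of a polynomial. We write $|x|$ for the Euclidean norm of a real or complex vector. The symbol $\|\cdot\|$ denotes the operator norm of a matrix and the $L^2$ norm of a function on a probability space.

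We use the configuration model. There are $N=nd$ half-edges, indexed by $[n]\times[d]$. The set of their perfect matchings is $\Omega$, and from now on $\QQ$ is the uniform measure on $\Omega$. Each $M\in\Omega$ defines a $d$-regular multigraph. Let $Y(M)$ count its \emph{defects}, meaning loops and pairs of parallel non-loop edges. Then $0\le Y\le dN$ and $\QQ(Y=0)\ge c$, and conditionally on $Y=0$ the graph has law $\sG_{n,d}$ \cite{Bol80}.

\section{Main Results}

\subsection{Setup and Definitions}

\begin{definition}
An algorithm \emph{certifies the bound $b$} if its output is at least $\MC_k(G)$ on every $d$-regular graph $G$, and is at most $b$ with high probability under $\sG_{n,d}$.

A sequence of polynomials $f_n$ in the entries of the adjacency matrix \emph{certifies the bound $b$} if $f_n(G)\ge1$ for every simple $d$-regular $G$ on $n$ vertices with $\MC_k(G)>b$, and $\E_{\sG_{n,d}}f_n^2\to0$.
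\end{definition}

The second notion follows \cite{KVWX23}. The inequality $f_n(G)<1$ proves that $\MC_k(G)\le b$, and it holds with high probability.

\subsection{Random Regular Graphs}

\begin{theorem}\label{thm:main}
Fix $d\ge3$, $k\ge2$ and $\eps>0$.
\begin{enumerate}
\item[(a)] Every $d$-regular graph or multigraph satisfies \eqref{eq:main}. The bound $\gamma_{d,k}+\eps$ is certified by a deterministic polynomial-time algorithm, and by polynomials of degree $O(\sqrt n\log^2n)$.
\item[(b)] There is $c>0$ such that no polynomials of degree at most $cn$ certify the bound $\gamma_{d,k}-\eps$.
\end{enumerate}
\end{theorem}

The \emph{lift conjecture} \cite[Conjecture 1.6]{KY24} states that, for every Ramanujan graph $H$, no polynomial-time algorithm distinguishes with high probability between $\sG_{n,d}$ and a random lift of $H$ in which an arbitrarily small constant fraction of the edges has been rewired.

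\begin{corollary}\label{cor:poly}
Under the lift conjecture, the infimum of the bounds certifiable in polynomial time equals $\gamma_{d,k}$, for all $d\ge3$ and $k\ge2$.
\end{corollary}

\begin{remark}
The hardness half of Corollary~\ref{cor:poly} is due to \cite{KY24} and remains conditional; the matching algorithm is new. That algorithm contains a rational approximation of $\gamma_{d,k}$ as a fixed constant. Like the main theorem of \cite{BBKMW}, our results address near-colorings and not exact colorings.
\end{remark}

\subsubsection{The Value of the Threshold}

We do not have a closed form for $\gamma_{d,k}$ in general. The next theorem collects what we can compute. Write $\psi(x)=\{x\}(1-\{x\})$, where $\{x\}$ is the fractional part.

\begin{theorem}\label{thm:values}
\leavevmode
\begin{enumerate}
\item[(a)] If $q\ge2k+1$, then
$\frac{k-1}{k}\big(1+\frac{2q-k/q}{d}\big)\le\gamma_{d,k}\le\frac{k-1}{k}\big(1+\frac{2q}{d}\big)$.
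\item[(b)] If $d-1$ is a square and $\Lambda=d+2q$, then $\gamma_{d,2}=2\lfloor\Lambda^2/4\rfloor/(d\Lambda)$.
\item[(c)] As $d\to\infty$,
\[
\gamma_{d,2}=\frac12+\frac qd-\frac{\psi(2q)}{4qd}+O(d^{-2}).
\]
\item[(d)] $343/363\le\gamma_{3,2}<0.9454$ and $\gamma_{4,2}<0.9119$.
\end{enumerate}
\end{theorem}

Part (a) reduces the loss from integrality in \cite{BBKMW} from $k$ to $k/q$. Part (c) shows that, for $k=2$, a loss of order $1/q$ is real. In (b), the case of odd $q$ agrees with Hoffman's bound and was noted in \cite{NRT25}. The lower bound $\gamma_{4,2}\ge113/124$ in the table is also from \cite{NRT25}.

\subsection{General Planted Models}

Our plantings are colored configuration models, of the kind used by Bordenave and Caputo \cite{BC15} to prescribe neighborhood statistics.

\begin{definition}[Templates]
A \emph{template} consists of a finite set $\Sigma$ of \emph{types}, an involution $a\mapsto\bar a$ of $\Sigma$, and a probability measure $\nu$ on $\Sigma^d$. We require that $\nu$ has rational weights and is invariant under permuting coordinates, and that its one-coordinate marginal $p$ satisfies $p(a)=p(\bar a)>0$. Points of the support of $\nu$ are \emph{stars}.

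A \emph{$k$-coloring} of the template is a map $\kappa:\Sigma\to[k]$ that is constant on the coordinates of each star. Its \emph{value} is $\sum_ap(a)\ind{\kappa(a)\ne\kappa(\bar a)}$.
\end{definition}

\begin{definition}[Planted model]
Call $n$ \emph{admissible} if every $n\nu(s)$ is an even integer. To sample from $\PP_0$, choose a uniformly random assignment $\tau$ of stars to vertices that uses each star $s$ exactly $n\nu(s)$ times. The half-edge $h=(v,i)$ receives the type $\tau_h=\tau(v)_i$. Then choose a uniform perfect matching among those that pair each type $a$ with $\bar a$.

To sample from $\PP_t$, follow this by $\lceil tN/2\rceil$ independent \emph{swaps}. A swap applies a uniformly random transposition of the half-edges to the matching.
\end{definition}

A $d$-regular multigraph $H$ gives a template whose types are the half-edges of $H$. The involution exchanges the two halves of each edge. (A half-loop is a fixed point, and counts as half an edge.) A star lists the half-edges at a uniform vertex in random order. Then $\PP_0$ is a random lift of $H$. The equitable block model is also a template; see Section~\ref{sec:ks}.

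Define self-adjoint operators on $L^2(p)$ by
\[
(Rf)(a)=f(\bar a),\qquad (Wf)(a)=\E_{s\sim\nu}[f(s_2)\mid s_1=a].
\]
Both fix the constants. The \emph{radius} $\rho$ of the template is the spectral radius of the non-backtracking operator $B=(d-1)RW$ on mean-zero functions. An edge survives the swaps with probability about $e^{-2t}$, so $\PP_t$ lies below the Kesten--Stigum threshold when
\begin{equation}\label{eq:ks}
\rho\,e^{-2t}<q.
\end{equation}

\begin{theorem}\label{thm:ldlr}
Fix a template and $t>0$ satisfying \eqref{eq:ks}. There are $c,C>0$ such that, for all large admissible $n$, the law $\PP_t$ conditioned on simplicity satisfies $\|L^{\le cn}\|\le C$ with respect to $\sG_{n,d}$.
\end{theorem}

\begin{theorem}\label{thm:ram}
Under the same hypotheses there is $c>0$ such that, for all large admissible $n$, a sample from $\PP_t$ is simple and Ramanujan with probability at least $c$.
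\end{theorem}

Lifts of Ramanujan graphs have $\rho\le q$, as do equitable block models below the threshold of \cite{BBKMW} (Lemmas~\ref{lem:bass} and~\ref{lem:round}). So Theorem~\ref{thm:ldlr} gives low-degree versions of the conjecture of \cite{BBKMW} and of the non-bipartite lift conjecture, at every positive noise level. The noise conventions differ slightly: we condition on simplicity once at the end, \cite{BBKMW} enforce it at each swap, and \cite{Yu26} deletes and rematches edges.

For comparison with Theorem~\ref{thm:ram}, noiseless random lifts of a Ramanujan graph satisfy $\lambda(G)\le2q+o(1)$ with high probability \cite{BC19}, and a local law for random lifts is proved in \cite{HX26}. Our proof uses random matrix theory only for the null model.

\section{Reduction from Detection to Certification}

Here we derive Theorem~\ref{thm:main} from Theorems~\ref{thm:ldlr} and~\ref{thm:ram}. We need the following standard approximations to step functions.

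\begin{lemma}\label{lem:step}
\leavevmode
\begin{enumerate}
\item[(a)] For $0<\delta\le1/2$ there is a polynomial $u_\delta:[0,1]\to[0,1]$ of degree $O(\delta^{-1/2}\log n)$ that is at least $1-n^{-10}$ on $[0,\delta]$ and at most $n^{-10}$ on $[2\delta,1]$.
\item[(b)] For $1\le x_0<x_1\le d$ there is a polynomial $[-d,d]\to[0,1]$ of degree $O(\log n/(x_1-x_0))$ that is at most $n^{-10}$ for $|x|\le x_0$ and at least $1-n^{-10}$ for $|x|\ge x_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the probability density on the circle proportional to $(\sin(m\omega/2)/\sin(\omega/2))^{2\ell}$, with $m=\lceil C/w\rceil$ and $\ell=\lceil C\log n\rceil$. It is a trigonometric polynomial of degree less than $m\ell$, and it gives mass at most $n^{-10}$ to $\{|\omega|\ge w\}$. Convolve it with the indicator of a symmetric arc. This yields a $[0,1]$-valued polynomial in $y=\sin^2(\omega/2)$ that steps between $0$ and $1$ across an angular window of width $2w$. The window $[\delta,2\delta]$ in $y$ has angular width at least $c\sqrt\delta$, which gives (a). For (b), substitute $y=x^2/d^2$.
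\end{proof}

\begin{proposition}\label{prop:value}
If a template of radius $\rho$ has a $k$-coloring of value $v$, then
\[
\gamma_{d,k}\ge v-\log\max\{1,\rho/q\}.
\]
\end{proposition}

\begin{proof}
The coloring gives a $k$-cut of value exactly $v$ in every sample from $\PP_0$. A swap changes at most two of the $N/2$ edges. Hence \emph{every} sample from $\PP_t$ satisfies
\begin{equation}\label{eq:survive}
\MC_k\ge v-2t-4/N.
\end{equation}
If $2t>\log\max\{1,\rho/q\}$, Theorem~\ref{thm:ram} provides simple Ramanujan samples for arbitrarily large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) The template of $G$ has a coloring of value $\MC_k(G)$. By Lemma~\ref{lem:bass}(b) below, its radius is at most $qe^{\theta(G)}$. Proposition~\ref{prop:value} now gives \eqref{eq:main}.

We may assume $2q\cosh\eps<d$. Fix rationals $b\in[\gamma_{d,k}+\eps/2,\gamma_{d,k}+\eps]$ and $x_0\in(2q,2q\cosh(\eps/2)]$. The algorithm outputs $b$ if $\lambda(G)\le x_0$, and $1$ otherwise. It is valid by \eqref{eq:main}, and it outputs $b$ with high probability by Friedman's theorem.

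For the polynomial certificate, let $g$ be given by Lemma~\ref{lem:step}(b) with this $x_0$ and with $x_1=2q\cosh\eps$. If $A$ is the adjacency matrix, put
\[
X=\frac1n\sum_{i\ge2}g(\lambda_i)=\frac{\operatorname{tr}g(A)-g(d)}{n},\qquad f=2-2u_{1/(4n)}(X).
\]
Then $0\le f\le2$, and $f$ has degree $O(\sqrt n\log^2n)$. If $\MC_k(G)>\gamma_{d,k}+\eps$, then $\lambda(G)>x_1$, so $X\ge1/(2n)$ and $f\ge1$. With high probability $X\le n^{-10}$, and then $f\le2n^{-10}$. Hence $\E f^2\to0$.

(b) Choose a Ramanujan graph $H$ with $\MC_k(H)>\gamma_{d,k}-\eps/2$. Use its template, which has $\rho\le q$, and $t=\eps/8$. By \eqref{eq:survive}, for large $n$ every sample from $\PP_t$ has $\MC_k>\gamma_{d,k}-\eps$. A certificate $f$ is therefore at least $1$ on every simple sample. If $\deg f\le cn$, Theorem~\ref{thm:ldlr} gives $\E_{\sG_{n,d}}f^2\ge C^{-2}$ for all large admissible $n$, a contradiction.
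\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
Theorem~\ref{thm:main}(a) gives one inequality. For the other, argue as in \cite{KY24}. Take $H$ as in the last proof. Lifts of $H$ with sufficiently little noise have $\MC_k>\gamma_{d,k}-\eps$, so an algorithm certifying that bound would distinguish them from $\sG_{n,d}$.
\end{proof}

\section{The Kesten--Stigum Condition and Explicit Plantings}\label{sec:ks}

\subsection{A Self-Adjoint Criterion}

We first replace $B$ by quadratic forms, in the manner of the Ihara--Bass formula \cite{Bas92} and the Bethe Hessian \cite{SKZ14}. Let $\mathcal V\subseteq L^2(\nu)$ consist of the functions that are invariant under permuting coordinates. Define $\sK:L^2(p)\to\mathcal V$ by $(\sK f)(s)=d^{-1/2}\sum_if(s_i)$. Then
\[
(\sK^*g)(a)=\sqrt d\,\E[g\mid s_1=a],\qquad \sK^*\sK=I+(d-1)W.
\]
Put $\sA=\sK R\sK^*$ and $\sD=\sK\sK^*$. Both map the constant $1$ to $d$, and $|\ip g{\sA g}|\le\ip g{\sD g}\le d\|g\|^2$. If $n_a(s)$ counts the coordinates of $s$ equal to $a$, then for real $g$,
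\begin{equation}\label{eq:forms}
\ip g{\sA g}=\sum_a\frac{\E[gn_a]\,\E[gn_{\bar a}]}{\E n_a},\qquad
\ip g{\sD g}=\sum_a\frac{\E[gn_a]^2}{\E n_a}.
\end{equation}

\begin{lemma}\label{lem:bass}
\leavevmode
\begin{enumerate}
\item[(a)] We have $\rho\le q$ if every real mean-zero $g\in\mathcal V$ satisfies
\begin{equation}\label{eq:bethe}
q\,|\ip g{\sA g}|\le(d-2)\|g\|^2+\ip g{\sD g}.
\end{equation}
\item[(b)] The template of a multigraph $H$ has $\rho\le qe^{\theta(H)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $Bf=\mu f$, where $f\ne0$ has mean zero and $|\mu|>q$. Then $\sK^*\sK f=(I+\mu R)f$, so $g=\sK f$ satisfies $(\mu R-I)\sK^*g=(\mu^2-1)f$. In particular $g\ne0$, and $g$ has mean zero. Normalize $\|g\|=1$, apply $\sK$, and pair with $g$. This shows that $\mu$ is a root of the real quadratic
\[
z^2-z\ip g{\sA g}+\ip g{\sD g}-1.
\]
The product of the roots lies in $[-1,q^2]$. So $\mu$ is real, and the other root lies in $(-q,q)$. The quadratic is then negative at $z=q\operatorname{sign}\mu$, which contradicts \eqref{eq:bethe}. This proves (a).

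In (b), $\mathcal V$ is the space of functions on $V(H)$, $\sA$ is the adjacency matrix of $H$, and $\sD=dI$. The quadratic equation gives $|\mu|+q^2/|\mu|\le\lambda(H)$, and so $|\mu|\le qe^{\theta(H)}$.
\end{proof}

A \emph{class template} has as its types ordered pairs $(i,j)$ of classes, with $\overline{(i,j)}=(j,i)$. A star of class $i$ has some number $n_j$ of coordinates $(i,j)$ for each $j$. The template is specified by the class probabilities $\pi_i$ and the law of $(n_j)_j$ given the class, subject to $\pi_i\E[n_j\mid i]=\pi_j\E[n_i\mid j]$. Unused types are discarded. If $g$ depends only on the class, then
\[
\sD g=dg,\qquad \sA g=\sum_jn_j\,g(j).
\]
The equitable block model has deterministic counts $n_j$. The next lemma bounds the cost of rounding them at random.

\begin{lemma}\label{lem:round}
Suppose that, given the class, each $n_j$ is either constant or supported on two consecutive integers, and at most $\ell<q-1/q$ of them are non-constant. Then $\rho\le q$, provided that every mean-zero function $g$ of the class satisfies
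\begin{equation}\label{eq:round}
|\ip g{\sA g}|+\frac{\E\,\Var(\sA g\mid\mathrm{class})}{q-1/q-\ell}\le2q\|g\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Split a mean-zero $g\in\mathcal V$ as $g_1+g_2$, where $g_1=\E[g\mid\text{class}]$. Then $\ip g{\sD g}\ge d\|g_1\|^2$. Each count has conditional variance at most its conditional mean. So \eqref{eq:forms} and Cauchy--Schwarz within each class give $|\ip{g_2}{\sA g_2}|\le\ip{g_2}{\sD g_2}\le\ell\|g_2\|^2$. Put $\sigma^2=\E\,\Var(\sA g_1\mid\text{class})$. By the AM--GM inequality and \eqref{eq:round},
\[
|\ip g{\sA g}|\le|\ip{g_1}{\sA g_1}|+2\sigma\|g_2\|+\ell\|g_2\|^2\le2q\|g_1\|^2+(q-1/q)\|g_2\|^2.
\]
Multiplying by $q$ gives \eqref{eq:bethe}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:values}: Upper Bounds}

The upper bound in (a) is Hoffman's, as is the one in (b) when $\Lambda$ is even. For the others, let $A$ be the adjacency matrix of a simple Ramanujan graph, and let $x\in\{\pm1\}^n$ be a cut. Inner products are averages over vertices. The cut has value $(d+y)/(2d)$, where $y=-\ip x{Ax}$.

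\paragraph{Part (b).} If $\Lambda$ is odd, every entry of $(A+2qI)x$ is odd. The spectrum of $A+2qI$ lies in $[0,\Lambda]$, so
\[
1\le\|(A+2qI)x\|^2\le\Lambda(2q-y).
\]
The cut therefore has value at most $(\Lambda^2-1)/(2d\Lambda)$.

\paragraph{Part (c).} We may assume $y\ge2q-1/q$. Let $\pi_\pm$ be the fractions of vertices on the two sides, and put $m=\pi_+-\pi_-$. Let $d_\pm$ and $V_\pm$ be the mean and variance of the number of cut edges at a random vertex of each side. Put $\lambda=d_++d_--d$.

The projection of $A(x-m)$ onto the functions constant on each side is $-\lambda(x-m)$. The remainder has squared norm $4(\pi_+V_++\pi_-V_-)$, and $\|x-m\|^2=4\pi_+\pi_-$. Hence
\[
\lambda^2+\frac{V_+}{\pi_-}+\frac{V_-}{\pi_+}\le4q^2,\qquad y=(1-m^2)\lambda-dm^2.
\]
It follows that $2q-1/q\le y\le\lambda\le2q$ and $dm^2\le1/q$. Next, $V_++V_-$ is the variance of a sum of two independent integer variables, and this sum has mean $d+\lambda$. So $V_++V_-\ge\psi(\lambda)\ge\psi(2q)-1/q$, because $\psi$ is $1$-Lipschitz. Therefore
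\[
4q(2q-y)\ge4q^2-\lambda^2\ge2\psi(2q)-O(1/q),
\]
with an absolute implied constant. This is the upper bound in (c).

\paragraph{Part (d).} As in \cite{NRT25}, we combine the spectral bound with local structure, but we use a test vector that depends nonlinearly on the cut. Suppose $m$ edges are uncut. Let $U_0$ be the set of their endpoints, and $U_1$ the set of vertices at distance one from $U_0$. Then $|U_0|\le2m$. At most $2m(d-1)$ edges leave $U_0$, so $|U_1|\le2m(d-1)$, and at most $2m(d-1)^2$ edges leave $U_0\cup U_1$.

For $\alpha,\beta\in[0,1]$, let $h$ equal $\alpha$ on $U_0$, $\beta$ on $U_1$, and $1$ elsewhere. Since $\lambda_n\ge-2q$, we have $\sum_{uv\in E}(x_uh_u+x_vh_v)^2\ge(d-2q)\sum_vh_v^2$. This gives $(d-2q)n\le2m\,\mathcal E$, where
\[
\mathcal E=2\alpha^2+(d-1)(\beta-\alpha)^2+(d-1)^2(1-\beta)^2+(d-2q)\big(1-\alpha^2+(d-1)(1-\beta^2)\big).
\]
So the cut has value at most $1-(d-2q)/(d\mathcal E)$. For $d=3$, take $(\alpha,\beta)=(0.45,0.87)$. Then $\mathcal E<1.0457$ and the value is below $0.94531$. For $d=4$, take $(\alpha,\beta)=(0.67,1)$. Then $\mathcal E<1.5199$ and the value is below $0.91186$.

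\subsection{Proof of Theorem~\ref{thm:values}: Lower Bounds}

By Proposition~\ref{prop:value}, it suffices to exhibit colored templates with $\rho\le q$.

\paragraph{Part (a).} Fix a rational $\lambda\in(0,2q-k/q]$, and take $k$ equally likely classes, one for each color. In class $i$, let $n_j$ have mean $(d+\lambda)/k-\lambda\ind{i=j}$, which is positive. Round these means up or down at random, preserving their expectations and their sum $d$. Symmetrize the rounding over permutations of the colors. The coloring has value $\frac{k-1}k(1+\lambda/d)$.

A mean-zero class function $g$ has $\ip g{\sA g}=-\lambda\|g\|^2$. Average the conditional covariance matrix of $(n_j)$ over the classes. The result is permutation invariant, annihilates the constants, and has trace at most $k/4$, so its norm is at most $1/2$. Hence $\E\,\Var(\sA g\mid\text{class})\le\frac12\sum_jg(j)^2=\frac k2\|g\|^2$. Since $q-1/q-k\ge q/2$, condition \eqref{eq:round} holds with $\ell=k$. Now let $\lambda$ tend to $2q-k/q$.

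\paragraph{Part (b).} Take two classes, $+$ and $-$, whose vertices have exactly $d_+=\lfloor\Lambda/2\rfloor$ and $d_-=\lceil\Lambda/2\rceil$ neighbors in the other class. These numbers are at most $d$ because $q\ge2$. The class probabilities are $d_-/\Lambda$ and $d_+/\Lambda$. Mean-zero class functions have eigenvalue $d-\Lambda=-2q$, so Lemma~\ref{lem:round} applies with $\ell=0$. The value is $2d_+d_-/(d\Lambda)$.

\paragraph{Part (c).} Let $d$ be large. By (b), we may assume that $2q$ is not an integer. Since $4q^2$ is an integer, $\psi(2q)\ge1/(10q)$. Choose a rational $\lambda$ with
\[
\frac2d\le2q-\frac{\psi(2q)}{2q}-\lambda\le\frac3d.
\]
Then $1/(20q)\le\psi(\lambda)\le\psi(2q)+1/q$. Write $d+\lambda=d_++d_-+r$, where $d_\pm$ are integers differing by at most one and $0<r<1$. Put $\pi_+=d_-/(d+\lambda)$ and $\pi_-=1-\pi_+$; both are $\frac12+O(1/d)$. Choose an integer $\mu\in[2q-13,2q-12]$ and put $u=d-d_+-1+r-\mu$, so that $0\le u\le d-d_+-1$. We use three classes.
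\[
\begin{array}{c|c|c|c|c}
\text{class}&\text{color}&\text{probability}&n_3&\text{mean of }n_2\\ \hline
1&+&\pi_+(1-r)&d_+&ur\\
2&+&\pi_+r&d_++1&d-d_+-1-u(1-r)\\
3&-&\pi_-&d-d_-&d_-\,r(d_++1)/(d_++r)
\end{array}
\]
Round $n_2$ at random, preserving its mean, and set $n_1=d-n_2-n_3$. The conditions $\pi_i\E[n_j\mid i]=\pi_j\E[n_i\mid j]$ follow by substitution. The value is $2\pi_-d_-/d=(d+\lambda)/(2d)-O(d^{-2})$, as required.

It remains to check \eqref{eq:round} with $\ell=2$. Let $\hat x$ be the color, centered and normalized. Let $z$ take the values $-r,1-r,0$ on the three classes. Then $\|z\|^2=\pi_+\psi(\lambda)$, and $\hat x$ and $\hat z=z/\|z\|$ form an orthonormal basis of the mean-zero class functions. From the table,
\[
\sA\hat x=-\lambda\hat x-b\hat z,\qquad \ip{\hat z}{\sA\hat z}=\mu,\qquad\text{where}\quad b^2=\frac{\psi(\lambda)}{\pi_-}\le2\psi(2q)+\frac3q.
\]
Also $\Var(\sA z\mid\text{class})=\Var(n_2\mid\text{class})\le1/4$. So for $g=\alpha\hat x+\beta\hat z$, the second term of \eqref{eq:round} is at most $11\beta^2$. It suffices to show
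\[
|-\lambda\alpha^2-2b\alpha\beta+\mu\beta^2|+11\beta^2\le2q(\alpha^2+\beta^2).
\]
This follows from the two determinant inequalities
\begin{align*}
(2q+\lambda)(2q-\mu-11)&\ge2q+\lambda\ge b^2,\\
(2q-\lambda)(2q+\mu-11)&\ge\Big(\frac{\psi(2q)}{2q}+\frac2d\Big)(4q-24)\ge2\psi(2q)+\frac3q\ge b^2.
\end{align*}

\paragraph{Part (d).} Use the labels $0,1,\bar1,\dots,4,\bar4,5$, where $\bar0=0$ and $\bar5=5$, and the following six multisets with weights $w_i$.
\[
\begin{array}{c|cccccc}
i&1&2&3&4&5&6\\ \hline
\text{labels}&\{0,1,1\}&\{\bar2,\bar2,4\}&\{\bar1,2,3\}&\{\bar1,3,3\}&\{\bar3,\bar4,5\}&\{\bar3,5,5\}\\
w_i&20&19&38&2&19&23
\end{array}
\]
A star has a uniform color $x\in\{\pm1\}$ and, independently, multiset $i$ with probability $w_i/121$. Its types are the pairs $(x,a)$, with $a$ in the multiset. The involution fixes $(x,0)$ and sends $(x,a)$ to $(-x,\bar a)$ for $a\ne0$. Only label $0$ is uncut, so the value is $1-20/363=343/363$.

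For $h\in\RR^6$, put $\sigma_a=\sum_iw_in_a(i)h_i$ and $m_a=\sum_iw_in_a(i)$. Note that $m_a=m_{\bar a}$. Define
\[
F_\pm(h)=\sum_iw_ih_i^2+\sum_a\frac{\sigma_a^2}{m_a}\mp\sqrt2\Big(\sum_{a\ne0}\frac{\sigma_a\sigma_{\bar a}}{m_a}-20h_1^2\Big).
\]
Gaussian elimination in the order $h_1,\dots,h_6$ gives the following pivots, rounded to the digits shown:
\[
F_+:\ 108.28,\ 76,\ 81.81,\ 2.200,\ 11.80,\ 0.0356;\qquad
F_-:\ 51.72,\ 76,\ 52.64,\ 2.200,\ 47.57,\ 65.86.
\]
So both forms are positive definite.

Reversing the colors commutes with $\sA$ and $\sD$, so we may check \eqref{eq:bethe} separately for $g=xh_i$ and for $g=h_i$. By \eqref{eq:forms}, the first case is exactly $F_\pm(h)\ge0$. The second asks that $F_\pm(h)\mp40\sqrt2\,h_1^2\ge0$ when $g$ has mean zero. This is clear for the lower sign. For the upper sign, the form is a rank-one perturbation of $F_+$, so it has at most one negative eigenvalue. It equals $121\ip g{(I+\sD-\sqrt2\sA)g}$, and the constants are an eigenvector with eigenvalue $4-3\sqrt2<0$. Hence it is nonnegative on their orthogonal complement. \qed

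\section{Low-Degree Analysis of Planted Regular Graphs}

This section works in the configuration model, and norms of functions on $\Omega$ are taken in $L^2(\QQ)$. Appendix~\ref{app:simple} passes to simple graphs.

\subsection{Preliminaries}

A \emph{$j$-matching} $S$ is a set of $j$ disjoint pairs of half-edges. Put $x_S(M)=\ind{S\subseteq M}$. The functions of degree at most $j$ form the space $V_j=\operatorname{span}\{x_S:|S|\le j\}$. Entries of the adjacency matrix have degree one.

We identify a function $F$ on $j$-matchings with a function on $2j$-tuples of half-edges. Its value is $F(\{h_1h_2,\dots,h_{2j-1}h_{2j}\})$ when the entries are distinct, and $0$ otherwise. Call $F$ \emph{harmonic} if its sum over any one coordinate vanishes when the others are fixed. A harmonic $F$ is orthogonal to every function that ignores some coordinate. In particular, for a symmetric kernel $U$ and any function $u$,
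\begin{equation}\label{eq:center}
\sum_SF(S)\prod_{hh'\in S}\big(U(h,h')+u(h)+u(h')\big)=\sum_SF(S)\prod_{hh'\in S}U(h,h').
\end{equation}
Write $\widehat F=\sum_SF(S)x_S$. Let $H_j$ be the space of all $\widehat F$ with $F$ harmonic on $j$-matchings, and let $H_0$ be the constants. Finally, put $\Delta f=\sum_\sigma(f-f\circ\sigma)$, where $\sigma$ runs over the transpositions of half-edges.

Harmonic representations are a standard tool on the slice \cite{FM19}, and the spectrum of $\Delta$ is known \cite{DH02}. We prove what we need directly.

\begin{lemma}\label{lem:harm}
\leavevmode
\begin{enumerate}
\item[(a)] $V_j=H_0\oplus\dots\oplus H_j$, and the sum is orthogonal.
\item[(b)] If $F$ is harmonic and $j\le N/4$, then $\|\widehat F\|^2\ge N^{-j}\sum_SF(S)^2$.
\item[(c)] $\Delta$ preserves $H_j$, and its eigenvalues there lie in $[2j(N-2j+1),\,2jN]$.
\end{enumerate}
\end{lemma}

\begin{proof}
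(a) Fix a $(j-1)$-matching $S'$ and a half-edge $h$ that it does not cover. Let $F$ be the indicator of the $j$-matchings of the form $S'\cup\{hh'\}$. Then $\widehat F=x_{S'}$. The harmonic functions are the orthogonal complement of all these indicators, so $V_j=V_{j-1}+H_j$.

Now let $S'$ cover a set $X$ with $|X|<2j$. On tuples with distinct entries, $\E[x_Sx_{S'}]$ depends only on which entries of $S$ lie in $X$ and on their values. It therefore agrees there with a linear combination of products $\prod_iu_i(h_i)$, in which each $u_i$ is $1$ or the indicator of a point of $X$. Each product either has a constant factor or repeats a point. In both cases it is orthogonal to every harmonic $F$. Thus $H_j\perp V_{j-1}$.

(b) Let $\Gamma\sim\chi^2_{N+1}$. A given $i$-matching lies in $M$ with probability
\[
r_i=\frac1{(N-1)(N-3)\cdots(N-2i+1)}=\E\,\Gamma^{-i}.
\]
If $S,S'$ are $j$-matchings and $S'$ covers $X$, then
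\[
\E[x_Sx_{S'}]=\E\,\Gamma^{-j}\prod_{hh'\in S}\big(\ind{hh'\in S'}+\Gamma^{-1}\ind{h\notin X}\ind{h'\notin X}\big).
\]
When summing against $F(S)$, \eqref{eq:center} lets us replace $\ind{h\notin X}\ind{h'\notin X}$ by $\ind{h\in X}\ind{h'\in X}$. After that, only perfect matchings $S$ of $X$ contribute. Expanding the product over subsets $S''\subseteq S\cap S'$ gives
\[
\|\widehat F\|^2=\sum_{|X|=2j}\ \sum_{S''}r_{2j-|S''|}\Big(\sum_{S\supseteq S'',\ S\text{ covers }X}F(S)\Big)^2.
\]
Keep the terms with $|S''|=j$, and use $r_j\ge N^{-j}$.

(c) The map $F\mapsto\widehat F$ commutes with $\Delta$, and $\Delta$ preserves harmonicity. Evaluate $\Delta F$ at a tuple with distinct entries. By harmonicity, replacing one entry by each of the $N-2j$ unused half-edges gives values that sum to $-F$. So the transpositions that move exactly one entry contribute $2j(N-2j+1)F$. Those that exchange two entries contribute a sum of $\binom{2j}2$ operators $I-(\text{coordinate swap})$, each of which lies between $0$ and $2I$.
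\end{proof}

The next lemma turns a spectral radius into a product of operator norms.

\begin{lemma}\label{lem:gauge}
Let $R,W$ be real symmetric matrices with $R$ invertible, and let $r$ exceed the spectral radius of $RW$. There is an invertible real matrix $\Theta$ with $\|\Theta^{-1}R\Theta^{-\top}\|=1$ and $\|\Theta^\top W\Theta\|\le r$.
\end{lemma}

\begin{proof}
Choose $P$ with $P^\top P=\sum_{i\ge0}r^{-2i}((RW)^i)^\top(RW)^i$. Then $\|PRWP^{-1}\|\le r$. Write $PRP^\top=OZJZO^\top$, where $O$ is orthogonal, $Z$ is positive diagonal, and $J$ is diagonal with entries $\pm1$. Put $\Theta=P^{-1}OZ$, so that $\Theta^{-1}R\Theta^{-\top}=J$. The matrix $W'=\Theta^\top W\Theta$ satisfies $ZW'Z^{-1}=JO^\top(PRWP^{-1})O$. So the spectral radius of $W'$ is at most $r$. Since $W'$ is symmetric, so is its norm.
\end{proof}

\subsection{The Noiseless Model}

\begin{proposition}\label{prop:level}
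For every template and every $\beta>\rho/q$, there are $c,C>0$ such that
\[
|\E_{\PP_0}f|\le C\beta^j\|f\|\qquad\text{for all }f\in H_j,\ 0\le j\le cn.
\]
\end{proposition}

\begin{proof}
If $|\Sigma|=1$ then $\PP_0=\QQ$. So assume $|\Sigma|\ge2$ and $j\ge1$. Let the coordinates of $\phi:\Sigma\to\RR^{|\Sigma|-1}$ form an orthonormal basis of the mean-zero functions in $L^2(p)$. In this basis
\[
R=\sum_ap(a)\phi(a)\phi(\bar a)^\top,\qquad W=\E_\nu\,\phi(s_1)\phi(s_2)^\top.
\]

We first write the planted moments as mixtures of products. There are $N_a=Np(a)$ half-edges of type $a$. Take independent variables $\Gamma_a=\Gamma_{\bar a}$, one for each orbit of the involution. If $a\ne\bar a$, let $\Gamma_a$ have the Gamma law of shape $N_a+1$ and scale $1$. If $a=\bar a$, let $\Gamma_a\sim\chi^2_{N_a+1}$. In the two cases $\E\,\Gamma_a^{-i}$ equals
\[
\frac1{N_a(N_a-1)\cdots(N_a-i+1)}\qquad\text{and}\qquad\frac1{(N_a-1)(N_a-3)\cdots(N_a-2i+1)}.
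\]
This is the probability that $i$ given disjoint pairs with types $\{a,\bar a\}$ are all matched. So, with $w_a=N_a/\Gamma_a$, every $j$-matching $S$ satisfies
\[
\PP_0(S\subseteq M\mid\tau)=N^{-j}\,\E_w\prod_{hh'\in S}K_w(\tau_h,\tau_{h'}),\qquad K_w(a,b)=\frac{w_a\ind{b=\bar a}}{p(a)}.
\]
Expanding the symmetric kernel $K_w$ in the basis $(1,\phi)$ gives, for some function $u$,
\[
K_w(a,b)=\phi(a)^\top R_w\phi(b)+u(a)+u(b),\qquad R_w=\sum_ap(a)w_a\phi(a)\phi(\bar a)^\top.
\]
The matrix $R_w$ is symmetric and linear in $w$, and it equals $R$ when all $w_a=1$.

Fix $\beta_1\in(\rho/q,\beta)$. Use Lemma~\ref{lem:gauge} to replace $\phi$, $R_w$ and $W$ by $\Theta^\top\phi$, $\Theta^{-1}R_w\Theta^{-\top}$ and $\Theta^\top W\Theta$. This preserves $\phi(a)^\top R_w\phi(b)$, as well as the identities $\E\phi=0$ and $W=\E\,\phi(s_1)\phi(s_2)^\top$. The spectral radius of $RW$ is $\rho/q^2$, so we may now assume
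\[
\|R\|=1,\qquad q\|W\|<\beta_1.
\]

For a real symmetric matrix $U$, put $z_U(S)=\E_\tau\prod_{hh'\in S}\phi(\tau_h)^\top U\phi(\tau_{h'})$. Let $f=\widehat F$ with $F$ harmonic. Apply \eqref{eq:center} for fixed $\tau$ and $w$, and then Cauchy--Schwarz and Lemma~\ref{lem:harm}(b):
\[
|\E_{\PP_0}f|=\Big|N^{-j}\,\E_w\sum_SF(S)z_{R_w}(S)\Big|\le\|f\|\ \E_w\Big(N^{-j}\sum_Sz_{R_w}(S)^2\Big)^{1/2}.
\]
By Lemmas~\ref{lem:vertex} and~\ref{lem:edge} below, the right side is at most $Cj^C(\beta_1(1+\eta))^j\|f\|$. Choose $\eta$ so that $\beta_1(1+\eta)<\beta$.
\end{proof}

\subsubsection{Averaging over the Stars}

\begin{lemma}\label{lem:vertex}
There are $c,C>0$ such that, for every real symmetric $U$ and $1\le j\le cn$,
\[
N^{-j}\sum_{|S|=j}z_U(S)^2\le Cj^C(\beta_1\|U\|)^{2j}.
\]
\end{lemma}

\begin{proof}
Let $\tau'$ be an independent copy of $\tau$, and put $\xi_h=\phi(\tau_h)\otimes\phi(\tau'_h)$. For a complex vector $x$, define the polynomial
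\[
\Psi(x)=\E_{\tau,\tau'}\prod_h(1+x^\top\xi_h),
\]
and let $\Psi_{2j}$ be its homogeneous part of degree $2j$. Diagonalizing $U\otimes U$ gives a complex matrix $L$ with $LL^\top=U\otimes U$ and $\|L\|=\|U\|$. If $g$ is a real standard Gaussian vector, Wick's formula gives
\begin{equation}\label{eq:wick}
\sum_Sz_U(S)^2=\E_{\tau,\tau'}\sum_S\prod_{hh'\in S}\xi_h^\top(U\otimes U)\xi_{h'}=\E_g\Psi_{2j}(Lg).
\end{equation}
We claim that there is $r_0>0$, independent of $n$, such that
\begin{equation}\label{eq:psi}
|\Psi(x)|\le C\exp(N\beta_1^2|x|^2/2)\qquad\text{for }|x|\le r_0.
\end{equation}

Suppose there are $\ell+1$ stars. The assignment $\tau'$ is an i.i.d.\ sample from $\nu$, conditioned on its star counts being equal to their means. By Stirling's formula, this event has probability at least $cn^{-\ell/2}$. We impose it by Fourier inversion. Let $\omega\in[-\pi,\pi]^{\ell+1}$ be indexed by the stars, with one coordinate fixed at $0$, and let $\bar\omega=\sum_s\nu(s)\omega_s$. Then
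\[
|\Psi(x)|\le Cn^{\ell/2}\int\prod_s|Z_s(x,\omega)|^{n\nu(s)}\,d\omega,
\]
where
\[
Z_s(x,\omega)=\E_{s'\sim\nu}\ e^{\mathrm i(\omega_{s'}-\bar\omega)}\prod_{i=1}^d\big(1+x^\top(\phi(s_i)\otimes\phi(s'_i))\big).
\]
Each $Z_s$ equals $1$ at the origin. It has no linear terms, because $\E\,\phi(s'_i)=0$ and $\E\,\omega_{s'}=\bar\omega$. Its terms bilinear in $x$ and $\omega$ vanish on averaging over $s\sim\nu$, because $\E\,\phi(s_i)=0$. So, near the origin,
\[
\sum_s\nu(s)\log Z_s=\binom d2x^\top(W\otimes W)x-\frac12\Var_\nu(\omega)+O(|x|^3+|\omega|^3).
\]
Here $\binom d2\|W\|^2<d\beta_1^2/2$, and $\Var_\nu(\omega)\ge c|\omega|^2$ since one coordinate is zero. Hence there is $r_1>0$ such that
\[
\prod_s|Z_s(x,\omega)|^{\nu(s)}\le\exp\big(d\beta_1^2|x|^2/2-c|\omega|^2\big)\qquad\text{for }|x|,|\omega|\le r_1.
\]
For $|\omega|\ge r_1$, compactness bounds every $|Z_s(0,\omega)|$ away from $1$. So, after decreasing $c$, the same inequality holds for all $\omega$ once $|x|\le r_0$ is small enough. Raising it to the power $n$ and integrating proves \eqref{eq:psi}.

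Now apply Cauchy's estimate to $\zeta\mapsto\Psi(\zeta x)$ on the circle $|\zeta x|^2=2j/(N\beta_1^2)$. For $j\le cn$ this circle is within the range of \eqref{eq:psi}. We obtain, for every $x$,
\[
|\Psi_{2j}(x)|\le C\Big(\frac{eN\beta_1^2|x|^2}{2j}\Big)^j.
\]
The vector $g$ has fixed dimension, so $\E|g|^{2j}\le Cj^C(2j/e)^j$ by Stirling's formula. Substituting into \eqref{eq:wick} finishes the proof.
\end{proof}

\subsubsection{Averaging over the Edge Weights}

\begin{lemma}\label{lem:edge}
For every $\eta>0$ there are $c,C>0$ such that $\E\|R_w\|^j\le C(1+\eta)^j$ for $1\le j\le cn$.
\end{lemma}

\begin{proof}
We have $\|R_w\|\le1+C\max_a|w_a-1|$. By the Chernoff bound for Gamma variables, the event $\|R_w\|>1+\eta$ has probability at most $Ce^{-c_1n}$, for some $c_1=c_1(\eta)>0$. The moment formulas above give $\E w_a^{2j}\le4^j$ when $8j\le N_a$. So $\E\|R_w\|^{2j}\le C^{2j}$. By Cauchy--Schwarz, the exceptional event contributes at most $C^{j+1}e^{-c_1n/2}$, which is bounded if $c$ is small.
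\end{proof}

\subsection{Adding Noise}

Let $T_t=\exp(-t\Delta/N)$. This Markov semigroup is the continuous-time version of the swaps.

\begin{proposition}\label{prop:config}
Under \eqref{eq:ks} there are $c,C>0$ such that, uniformly over $f$ of degree at most $cn$,
\[
|\E_{\PP_0}T_tf|\le C\|f\|,\qquad|\E_{\PP_t}f-\E_{\PP_0}T_tf|\le o(1)\|f\|.
\]
\end{proposition}

\begin{proof}
We have $\E_{\PP_t}f=\E_{\PP_0}T'f$, where $T'=(I-\Delta/\binom N2)^{\lceil tN/2\rceil}$. By Lemma~\ref{lem:harm}(c), both $T_t$ and $T'$ preserve $H_j$. For $j\le(N-1)/4$ their norms on $H_j$ are at most $\exp(-2tj(1-2j/N))$. For fixed $j$, both are within $o(1)$ of $e^{-2tj}I$ on $H_j$.

Choose $\beta\in(\rho/q,e^{2t})$. Then choose $c$ so small that Proposition~\ref{prop:level} applies and $\beta e^{-2t(1-2c/d)}<1$. Decompose $f$ by Lemma~\ref{lem:harm}(a) and apply Proposition~\ref{prop:level} to each component. The first claim follows by summing a geometric series, and the second by dominated convergence.
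\end{proof}

\section{The Ramanujan Property}

\begin{proof}[Proof of Theorem~\ref{thm:ram}]
Lemma~\ref{lem:detector} below gives $f:\Omega\to[0,1]$ of degree $o(n)$ with $\E_\QQ f\ge c$, such that $f\le n^{-10}$ unless the graph is simple and Ramanujan. Lemma~\ref{lem:transfer} shows that $\E_{\PP_t}f$ is bounded away from zero.
\end{proof}

\subsection{Transferring Positive Probability}

Proposition~\ref{prop:config} bounds planted expectations from above, and we need a bound from below. The extra ingredient is a weak form of reverse hypercontractivity. Its connection with the Poincar\'e inequality is due to Mossel, Oleszkiewicz and Sen \cite{MOS13}.

\begin{lemma}\label{lem:transfer}
Assume \eqref{eq:ks} and $t>0$. If $f:\Omega\to[0,1]$ has degree $o(n)$ and $\E_\QQ f\ge\alpha$ for a constant $\alpha>0$, then $\liminf\E_{\PP_t}f>0$ along admissible $n$.
\end{lemma}

\begin{proof}
For $r>0$, the function $f_r=T_rf$ takes values in $(0,1]$. Put $y(r)=-\E_\QQ\log f_r$. By Lemma~\ref{lem:harm}(c), the spectral gap of $\Delta/N$ is at least $1$. Using $(a-b)^2/(ab)\ge(\log a-\log b)^2$, we get
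\[
y'(r)=-\frac1{2N}\sum_\sigma\E_\QQ\frac{(f_r-f_r\circ\sigma)^2}{f_r\cdot(f_r\circ\sigma)}
\le-\frac1N\ip{\log f_r}{\Delta\log f_r}\le-\Var_\QQ(\log f_r).
\]
Since $\QQ(f_r\ge\alpha/2)\ge\alpha/2$, this variance is at least $\frac\alpha2\big(y(r)-\log\frac2\alpha\big)_+^2$. Integrating the differential inequality gives $y(r)\le\log\frac2\alpha+\frac2{\alpha r}$.

Fix $r\in(0,t)$ such that \eqref{eq:ks} still holds for $t-r$, and fix $\eta>0$. By Markov's inequality applied to $-\log f_r$, there is $\delta>0$, independent of $n$, with $\QQ(f_r\le\delta)\le\eta$. Choose an integer $m$ with $(1-\delta)^{2m}\le\eta$. The function $(1-f_r)^m$ has degree $o(n)$ and squared norm at most $2\eta$. By Proposition~\ref{prop:config} at time $t-r$,
\[
1-m\,\E_{\PP_0}T_tf\le\E_{\PP_0}T_{t-r}\big[(1-f_r)^m\big]\le C\sqrt{2\eta}.
\]
The constant $C$ does not depend on $\eta$, so we may arrange $C\sqrt{2\eta}\le1/2$. Then $\E_{\PP_0}T_tf\ge1/(2m)$, and the second part of Proposition~\ref{prop:config} completes the proof.
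\end{proof}

\subsection{A Polynomial That Recognizes Ramanujan Graphs}

We use the following results for the null model.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{HMY24}}]\label{thm:hmy}
Fix $d\ge3$ and let $G\sim\sG_{n,d}$.
\begin{enumerate}
\item[(a)] For every $\eta>0$, with high probability each of $\lambda_2,\dots,\lambda_n$ is within $O(n^{-2/3+\eta})$ of the corresponding quantile of the Kesten--McKay law.
\item[(b)] Each of $n^{2/3}(\lambda_2-2q)$ and $n^{2/3}(-\lambda_n-2q)$ converges in distribution to a positive multiple of a Tracy--Widom$_1$ variable.
\end{enumerate}
\end{theorem}

The Tracy--Widom$_1$ law is continuous and gives mass about $0.83$ to $(-\infty,0)$. The Kesten--McKay density vanishes like a square root at $\pm2q$. So, for large $n$, with probability at least $0.6$,
\begin{equation}\label{eq:good}
\lambda(G)\le2q-n^{-0.7}\qquad\text{and}\qquad\#\{i\ge2:|\lambda_i|\ge2q-2n^{-0.4}\}\le Cn^{0.4}.
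\end{equation}

Resolving one eigenvalue at this scale costs degree about $n^{0.7}$. Detecting one bad eigenvalue among $n$ costs a further factor $\sqrt n$, which is too much. We therefore amplify in two stages, an idea borrowed from Ambainis's variable-time amplitude amplification \cite{Amb12}.

\begin{lemma}\label{lem:detector}
There is $f:\Omega\to[0,1]$ of degree $O(n^{0.91}\log^2n)$ such that $\E_\QQ f\ge c$, and $f\le n^{-10}$ whenever the graph is not simple or not Ramanujan.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:step}(b) to the windows $[2q-2n^{-0.4},2q-n^{-0.4}]$ and $[2q-n^{-0.7},2q]$. Call the resulting polynomials $g_1$ and $g_2$, and put
\[
X_1=\frac1n\sum_{i\ge2}g_1(\lambda_i),\qquad X_2=\frac1n\sum_{i\ge2}g_1(\lambda_i)g_2(\lambda_i).
\]
Writing these sums as traces shows that they have degrees $O(n^{0.4}\log n)$ and $O(n^{0.7}\log n)$. On all of $\Omega$ we have $0\le X_2\le X_1\le1$.

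Let $K=n^{0.42}$, $\delta=K/n$ and $m=\lfloor(2\delta)^{-1/2}\rfloor$. Define a polynomial $P$ of degree $m-1$ by $P(\sin^2\omega)=\sin^2(m\omega)/\sin^2\omega$. On $[0,1]$ it satisfies $0\le yP(y)\le1$ and $0\le P(y)\le m^2$. If $\omega\in[0,\pi/2]$ and $\sin^2\omega\le2\delta$, then $m\omega\le\pi/2$. So $P\ge4m^2/\pi^2$ on $[0,2\delta]$. Put
\[
Z=X_2P(X_1)\in[0,1],\qquad f=u_\delta(X_1)\cdot u_{1/(40K)}(Z)\cdot u_{1/(2dN)}\Big(\frac{Y}{dN}\Big).
\]
Since $m\le n^{0.29}$, the degree of $Z$ is $O(n^{0.7}\log n)$. The defect count $Y$ has degree two, and $\sqrt K=n^{0.21}$. So $f$ has the stated degree, and it takes values in $[0,1]$.

If the graph is not simple, the third factor is at most $n^{-10}$. If $X_1\ge2\delta$, so is the first. Suppose that $X_1<2\delta$ and the graph is not Ramanujan. Then $X_2\ge1/(2n)$, so $Z\ge2m^2/(\pi^2n)\ge1/(20K)$ and the second factor is at most $n^{-10}$.

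Finally, a simple graph satisfying \eqref{eq:good} has $X_1\le\delta$, $Z\le m^2n^{-10}$ and $Y=0$. So $f=1-o(1)$ on an event whose $\QQ$-probability is bounded below.
\end{proof}

\appendix

\section{From Multigraphs to Simple Graphs}\label{app:simple}

A polynomial that is small on simple graphs may be very large on multigraphs, so Theorem~\ref{thm:ldlr} does not follow from Proposition~\ref{prop:config} by conditioning alone. We first extend the polynomial using a local repair rule, and then cut it off.

\begin{lemma}\label{lem:repair}
There is a constant $b=b(d)$ such that, for large $n$, some map $\Phi$ from $\Omega$ to the simple $d$-regular graphs on $[n]$ has the following properties.
\begin{enumerate}
\item[(a)] If the graph of $M$ is simple, it equals $\Phi(M)$.
\item[(b)] Each adjacency entry of $\Phi(M)$ has degree at most $b$ as a function of $M$.
\item[(c)] Each graph has at most $C^n$ preimages.
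\end{enumerate}
\end{lemma}

\begin{proof}
Partition $[n]$ into blocks of sizes between $d+1$ and $2d+1$. Call a block \emph{dirty} if one of its vertices lies on a defect, and \emph{clean} otherwise. For a vertex $v$ in a block $U$, and for any block $U'$, we define a target degree $r(v,U')$.

If $U$ is clean, $r(v,U')$ is the number of half-edges at $v$ that are matched into $U'$. If $U$ is dirty, list its half-edges so that those matched into the same block are consecutive, and deal them cyclically to the vertices of $U$. Then $r(v,U')$ counts the half-edges dealt to $v$ that are matched into $U'$. In both cases $\sum_{U'}r(v,U')=d$. For a dirty $U$ and a fixed $U'$, the numbers $r(v,U')$ differ by at most one.

Keep the edges whose ends both lie in clean blocks. For every other pair of blocks $U,U'$, where $U$ is dirty, replace the edges between them by a simple graph with the target degrees. Such a graph exists, for the following reasons.
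\begin{itemize}
\item If $U\ne U'$, list each $v'\in U'$ consecutively $r(v',U)\le d$ times. Deal this list cyclically to $U$, beginning with the vertices of larger target degree. Since $|U|>d$, no edge is repeated.
\item If $U=U'$, the required number of edges is at most $d|U|/2\le\binom{|U|}2$. Among simple graphs on $U$ with that many edges, take one that minimizes the sum of squared degrees. Its degrees differ by at most one, since otherwise an edge could be moved to lower the sum. Relabel its vertices to meet the targets.
\end{itemize}

Make these choices by fixed rules. Then (a) is clear. The edges of $\Phi(M)$ between $U$ and $U'$ depend only on the partners of the half-edges in $U\cup U'$. A function of the partners of $b$ fixed half-edges has degree at most $b$, so (b) holds with $b=2d(2d+1)$. The repair preserves the number of edges within each block and between each pair of blocks. Hence all preimages of a graph lie in one orbit of the group that permutes half-edges within blocks. This group has order at most $C^n$, which gives (c).
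\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ldlr}]
Let $c_0$ be the constant $c$ of Proposition~\ref{prop:config}. Put $K=\lfloor c_1n\rfloor$, where $0<c_1\le c_0/4$ is small.

We first show that linearly many defects are very unlikely. Under $\QQ$ and under $\PP_0$, any $j$-matching with $j\le K$ lies in $M$ with probability at most $(C/n)^j$. The same holds under $\PP_t$, because the swaps apply an independent permutation of the half-edges. If $Y>K$, a greedy choice gives $i=\lceil K/(2d)\rceil$ edge-disjoint defects. There are $O(n)$ possible loops and $O(n^2)$ possible parallel pairs. A union bound therefore gives, under both $\QQ$ and $\PP_t$,
\begin{equation}\label{eq:defects}
\Pr(Y>K)\le C^i/i!\le n^{-c_2n}
\end{equation}
for some $c_2>0$ and all large $n$.

Let $f$ have degree $D\le c_3n$ and satisfy $\E_{\sG_{n,d}}f^2\le1$. By Lemma~\ref{lem:repair}, $g=f\circ\Phi$ lies in $V_{bD}$. There are at most $|\Omega|$ simple $d$-regular graphs, so part (c) of that lemma gives $\|g\|^2\le C^n$. The sum of the squares of an orthonormal basis of $V_{bD}$ is invariant under permutations of the half-edges. These act transitively on $\Omega$, so the sum equals $\dim V_{bD}$ everywhere. By Cauchy--Schwarz,
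\[
\max_\Omega g^2\le\dim V_{bD}\cdot\|g\|^2\le N^{2bD}C^n.
\]

Let $\chi=\prod_{j=1}^K(1-Y/j)$. It has degree at most $2K$, equals $1$ when $Y=0$, and vanishes when $1\le Y\le K$. When $Y>K$ we have $|\chi|=\binom{Y-1}K\le2^{dN}$. If $c_3$ is small enough, then for large $n$ the function $g\chi$ has degree at most $c_0n$ and satisfies $\max_\Omega(g\chi)^2\le n^{c_2n/2}$. By \eqref{eq:defects},
\[
\|g\chi\|^2\le1+o(1),\qquad\E_{\PP_t}[g\chi]=\E_{\PP_t}\big[f\,\ind{Y=0}\big]+o(1).
\]
Proposition~\ref{prop:config} now gives $\E_{\PP_t}[f\,\ind{Y=0}]\le C$. Finally, $\PP_t(Y=0)\ge c$ by Theorem~\ref{thm:ram}, whose proof did not use the present theorem. Dividing by this probability gives the result.
\end{proof}

\end{document}
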